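# Strict concavity of the last-passage shape function and unconditional large deviations for geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alberts, Basu, Groathouse and Shen found the large deviation rate for the midpoint of a geodesic in planar last-passage percolation. They assumed that the limit shape is not flat between the diagonal and the target direction. We prove this assumption. More generally, for i.i.d. weights with $2+\eta$ moments, the shape function has no flat piece other than the oriented percolation cone. We deduce the midpoint large deviation theorem for every displacement, with a strictly positive rate. We also allow atoms and bounded weights, and show that the same rate governs the maximal displacement of the geodesic.

## 1. Introduction

Let $(\omega_x)_{x\in\mathbb Z^2}$ be i.i.d. All paths are up-right. Let $G(x,x')$ be the largest weight of a path from $x$ to $x'$, with the first site excluded. Put $\omega^*=\operatorname{ess\,sup}\omega_0\le\infty$ and $p^*=\mathbb P(\omega_0=\omega^*)$. Let $\vec p_c$ be the critical probability of oriented site percolation.

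We use two known facts, valid when $\mathbb E|\omega_0|^{2+\eta}<\infty$ for some $\eta>0$.

**(F1)** (Martin [9].) There is a continuous, concave, symmetric, 1-homogeneous function $g$ on $\mathbb R^2_{\ge0}$ such that almost surely $\max_{|x|_1=n}|G(0,x)-g(x)|=o(n)$. Superadditivity and Fatou's lemma then give $0\le g(x)-\mathbb EG(0,x)=o(|x|_1)$.

**(F2)** (See [6, Theorem 2.2], which goes back to [5].) The set $\{x\ne0:g(x)=\omega^*|x|_1\}$ is empty if $p^*<\vec p_c$. It is the diagonal if $p^*=\vec p_c$, and it has nonempty interior if $p^*>\vec p_c$.

For $|t|\le1/2$, put $\mu_t=g(\frac12+t,\frac12-t)$, $x_n(t)=(\lfloor n/2+tn\rfloor,\lfloor n/2-tn\rfloor)$ and
$$\mathcal J_t(r)=-\lim_n n^{-1}\log\mathbb P\big(G(0,x_n(t))\ge rn\big).$$
Let $\Gamma_n$ be the rightmost geodesic from $(0,0)$ to $(n,n)$. Let $\mathrm{Mid}_n$ be its site on the line $x_1+x_2=n$, and let $D_n=\max_{x\in\Gamma_n}(x_1-x_2)/2$.

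### Previous results

Alberts, Basu, Groathouse and Shen [2, Theorem 1.1] treat nonnegative, continuous, unbounded weights with an exponential moment. They show that a midpoint displacement $tn$ has probability $e^{-2n\mathcal J_t(\mu_0)+o(n)}$, *provided that* $\mu_t<\mu_0$. For general weights they verify this proviso only for $t$ close to $1/2$.

For the same class of weights, Agarwal [1] proves a path-level large deviation principle and recovers the midpoint tail formula for $t<1/2$. The rate $\mathcal J_t(\mu_0)$ vanishes if $\mu_t=\mu_0$. So neither result shows that a small macroscopic displacement is unlikely.

In 2026, OpenAI [10] gave a proof of strict convexity and differentiability of the limit shape for undirected first-passage percolation with exponential weights. Janjigian, Rassoul-Agha and Seppäläinen [6] proved that $g$ is differentiable when $\omega_0^+$ has more than four moments and $\omega_0^-$ has more than one. They announce an adaptation of the strict convexity argument to last-passage percolation as future work ([6, §1.4], [7, §1.4 and Remark 3.3]). I know of no available proof.

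### New results

**Theorem 1.** *Suppose that $\omega_0\ge0$, that $\mathbb Ee^{\alpha\omega_0}<\infty$ for some $\alpha>0$, and that $p^*<\vec p_c$. Then for every $t\in(0,1/2]$, each of the events*
$$\{\mathrm{Mid}_n\cdot e_1=\lfloor n/2+tn\rfloor\},\qquad\{\mathrm{Mid}_n\cdot e_1\ge\lfloor n/2+tn\rfloor\},\qquad\{D_n\ge tn\}$$
*has probability $e^{-2n\mathcal J_t(\mu_0)+o(n)}$. Moreover $0<\mathcal J_t(\mu_0)<\infty$, and this rate is strictly increasing in $t$.*

The condition $p^*<\vec p_c$ holds for every continuous law and every unbounded law. It cannot simply be dropped, since small displacements are not rare when $p^*>\vec p_c$ [2, §1.1]. The main work is the following theorem.

**Theorem 2.** *Let the weights be real-valued, with $\mathbb E|\omega_0|^{2+\eta}<\infty$ for some $\eta>0$. If $g$ is linear on a cone with nonempty interior, then $\omega^*<\infty$ and $g(x)=\omega^*|x|_1$ on that cone. Hence $t\mapsto\mu_t$ is strictly concave if and only if $p^*\le\vec p_c$.*

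Theorem 2 is qualitative and gives no curvature bound.

### Method and credit

The proof of Theorem 2 has the same architecture as the strict convexity argument outlined in [10, §1.2]. A Damron–Hanson cocycle [4] defines a nonnegative cost, and local endpoint potentials approximate the cocycle. A long geodesic towards an end of the flat piece supplies cheap crossings. After rare failures are repaired, the cost contracts from one scale to the next. No result of [10] is used.

Two features let us treat general weights.

- We contract a supremum over all larger scales. This gives local gains a tail exponent larger than 2 (Lemma 8), so a greedy path bound controls them.
- We finish by showing that a flat piece forces $g(x)-\mathbb EG(0,x)$ to stay bounded. This needs no regularity of the weight law.

## 2. Preliminaries

In Sections 2–6 we assume the moment condition of Theorem 2, and that $g$ agrees with a linear function $\ell$ on an open cone. By concavity, $g\le\ell$ on the quadrant.

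Call $t(x)=x_1+x_2$ the *time* of $x$. Choose a linear function $y$ such that
$$\{g=\ell\}=\{|y|\le t\}.$$
In these sections, vectors are written in $(t,y)$ coordinates and $\|x\|=\max(|t(x)|,|y(x)|)$. "Left" means smaller $y$. For a pair $(x,x')$ we write $\Delta t=t(x'-x)$ and $\Delta y=y(x'-x)$, and we call the segment $[x,x']$ its *chord*. A path is *within $r$* of a line or graph if their $y$-coordinates differ by at most $r$ at equal times.

One step changes $y$ by at most a constant $v$. Two paths that exchange their left-right order must meet.

Constants $C$ depend only on the weight law and $\ell$. All widths are at least a constant $b_0\gg v$. Times are rounded to integers and vectors are rounded to the lattice. The geometric constructions have slack proportional to the width, so rounding does not affect them.

For a path $\gamma$ from $x$ to $x'$, put
$$W(\gamma)=\sum_{z\in\gamma\setminus\{x\}}\omega_z-\ell(x'-x).$$
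Let $T(x,x')=\max_\gamma W(\gamma)$, and let $a(u)=-\mathbb ET(0,u)$. Then $a(u)\ge\ell(u)-g(u)\ge0$.

The first lemma is the usual greedy path bound; compare [9].

**Lemma 1.** *Let $\xi(i,j)\ge0$ satisfy $\mathbb P(\xi(i,j)>\lambda)\le\psi(\lambda)$. Suppose these variables split into $D$ families, each consisting of independent variables. Then*
$$\mathbb E\max\sum_{i=1}^n\xi(i,j_i)\le C_D\,n\int_0^\infty\sqrt{\psi(\lambda)}\,d\lambda,$$
*where the maximum is over integer sequences with $j_0=0$ and $|j_i-j_{i-1}|\le D$.*

*Proof.* It suffices to treat independent indicators of mean at most $\theta$, and then integrate over levels. By the AM–GM inequality, at most $\binom nk(3Dn/k)^k$ sets of $k$ points lie on an allowed sequence. So the maximum is at least $k$ with probability at most $\min\{1,(C_Dn\sqrt\theta/k)^{2k}\}$. Sum over $k\ge1$. ∎

Fix $\kappa=\min(1/5,\eta/8)$, $\chi=1/(1+\kappa)<1$ and $q=2/\chi\in(2,3)$.

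**Lemma 2.** *For all $n,k\ge1$,*
$$\mathbb E\max\sum_{i=1}^k\big[T(x_{i-1},x_i)+a(x_i-x_{i-1})\big]\le Ckn^{1-\kappa},$$
*where the maximum is over sites $0=x_0\le x_1\le\dots\le x_k$ with $t(x_i)=in$.*

*Proof.* Clip the weights to $[-n^{1/4},n^{1/4}]$. By Lemma 1, this changes the left side by at most $Ckn^{1-\eta/8}$, including the change in $a$.

After clipping, each of the $(n+1)^k$ sums is a centred function of $kn$ independent time levels. Each level affects it by at most $2n^{1/4}$. The Azuma–Hoeffding inequality bounds the expected maximum by $Ckn^{3/4}\sqrt{\log(n+1)}$. ∎

An *edge geodesic* of duration $N$ is a geodesic from $0$ to a fixed site of the quadrant with $t=N$ and $|y-N|\le2v$. By (F1), its expected $W$-weight is $o(N)$.

**Lemma 3.** *Let $u_1,\dots,u_k$ be the increments of an edge geodesic of duration $kn$ over successive time intervals of length $n$. Then*
$$\lim_{n\to\infty}\limsup_{k\to\infty}\frac1{kn}\,\mathbb E\sum_i|y(u_i)-n|=0.\tag{1}$$
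*For all large $n$ there are sites $u^\pm$ at time $n$ with $\pm y(u^\pm)\ge n/2$ and $a(u^\pm)\le Cn^{1-\kappa}$.*

*Proof.* Lemma 2 gives $\mathbb E\sum_ia(u_i)\le Ckn^{1-\kappa}+o(k)$.

For $\delta>0$, compactness gives $c_\delta>0$ such that $\ell-g\ge c_\delta t$ on the part of the quadrant where $y\ge(1+\delta)t$. Hence
$$(y(u_i)-n)_+\le\delta n+v\,a(u_i)/c_\delta.$$
Since $|\sum_i(y(u_i)-n)|\le2v$, this proves (1).

Markov's inequality, applied to $u_i$ with a uniformly random index $i$, now gives $u^+$. The other edge of the cone gives $u^-$. ∎

**Lemma 4 (costs).** *On an extended probability space there are integrable edge costs $c\ge0$, jointly stationary with $\omega$, with the following properties. Write $c(\gamma)$ for the total cost of a path.*

1. *There is a field $U$ on $\mathbb Z^2\times\mathbb Z^2$ with mean zero and $U(x,x'')=U(x,x')+U(x',x'')$, such that $W(\gamma)+c(\gamma)=U(x,x')$ for every path $\gamma$ from $x$ to $x'$.*
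2. *For each $n$, the weights at times $\le n$ are independent of the family formed by all later weights and all $U(x,x')$ with $t(x),t(x')\ge n$.*

*Proof.* Let $F_n(x)=\max_{t(x')=n}T(x,x')$. Take $n$ uniform on $\{1,\dots,N\}$, independently of $\omega$. For $t(x)<n$ put
$$c_N(x,x+e_i)=F_n(x)-F_n(x+e_i)-\omega_{x+e_i}+\ell(e_i)\ge0,$$
and put $c_N=0$ on the other edges.

Lemma 2 with $k=1$ gives $\mathbb EF_n(0)\le Cn^{1-\kappa}$ for each fixed $n$. Telescoping in $n$ then gives
$$\limsup_N\mathbb Ec_N(x,x+e_i)\le\ell(e_i)-\mathbb E\omega_0.$$
So $(\omega,c_N)$ has a subsequential weak limit, and the averaging over $n$ makes it stationary. In the limit, $W+c$ depends only on the endpoints of a path. It therefore extends to an additive field $U$. The independence in (2) passes to the limit.

The function $x\mapsto\mathbb EU(0,x)$ is linear. By Fatou's lemma it is nonpositive at $e_1$ and $e_2$. It dominates $g-\ell$, which vanishes at an interior point of the quadrant. Hence it is zero. ∎

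Among paths with the same endpoints, maximizing $W$ is thus the same as minimizing cost.

## 3. Cheap paths along lines

Let $\rho(b)$ be the least number with the following property. For every line of slope $dy/dt=\pm1/2$ and every integer time interval $I$, the cheapest path over $I$ within $b$ of the line has expected cost at most $\rho(b)|I|$. The endpoints of the path are free. The function $\rho$ is finite and nonincreasing on $[b_0,\infty)$.

**Lemma 5.** *Suppose that for each of the two slopes, and along a sequence $N\to\infty$, some random path over $[0,N]$ within $b$ of a fixed line of that slope has expected cost at most $(\beta+o(1))N$. Then $\rho(b+2v)\le\beta$. Moreover, $\rho(b)\le Cb^{-\kappa}$.*

*Proof.* Given a line and an interval $I$, cut the long path into pieces of duration $|I|$. Each piece lies in a deterministic lattice translate of the $(b+2v)$-neighbourhood of the given line over $I$. Stationarity gives the first claim.

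For the second, concatenate geodesics with the displacements $u^\pm$ of Lemma 3. Use $u^+$ when left of the line and $u^-$ otherwise. The path stays within $Cn$ of the line, and each geodesic has expected cost $a(u^\pm)\le Cn^{1-\kappa}$. ∎

It follows that
$$S(b):=\sup_{\lambda\ge1}\lambda^\kappa\rho(\lambda b)<\infty.$$
Sections 4 and 5 prove the following.

**Proposition A.** *There is a constant $K>1$ such that, for every $\varepsilon>0$, we have $\rho(Kb)\le\varepsilon S(b)$ for all sufficiently large $b$.*

We will use two constructions repeatedly.

**Following a zigzag.** Let $\sigma\in\{1/2,1\}$. Consider a polygonal graph whose pieces have slopes alternately $\sigma$ and $-\sigma$, and durations at least $10b$. Extend each piece by time $3b$ at both ends, and choose a path within $b$ of each extended piece.

Consecutive paths exchange order, so they meet within time $3b$ of the corner. Switching at these meetings gives a path within $8b$ of the zigzag. If $\sigma=1/2$ and we choose cheapest paths, its expected cost is at most $2\rho(b)$ times the duration.

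**Sweepers.** Let $\Lambda$ be a line of slope at most $\sigma/2$ in absolute value. Follow a zigzag that bounces between $\Lambda-10b$ and $\Lambda+10b$. Its pieces have durations between $10b$ and $80b$. We call the resulting path a *$b$-sweeper* about $\Lambda$. It has these properties:

- It stays within $20b$ of $\Lambda$.
- In every time interval of length $300b$, it crosses the band $\{|y-\Lambda|\le b\}$ completely in both directions. In particular, it meets every path that stays in the band during that interval.
- For $\sigma=1/2$, it can be built over any interval $I$ with $|I|\ge b$ at expected cost at most $C\rho(b)|I|$.

Sweepers have $\sigma=1/2$ unless stated otherwise.

## 4. Hubs and local passage times

Fix $b$ and write $S=S(b)$. We may assume $S>0$, since otherwise the bound in Proposition A is trivial. No constant below depends on $b$.

We will attach to each site $x$ a nearby random site $z(x)$, called its *hub*, and a number $h(x)$. Given these, define
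$$V(x,x')=U(z(x),z(x'))-h(x)+h(x'),$$
$$X_r(x,x')=\max_\gamma W(\gamma)-h(x)+h(x').$$
The maximum is over paths from $z(x)$ to $z(x')$ within $r\le\infty$ of the chord $[x,x']$, and $\max\emptyset=-\infty$. The field $V$ is additive, and
$$V-X_r\ge0\ \text{ is the cost of the maximizing path.}\tag{2}$$

Call $(x,x')$ *$w$-admissible* if $|\Delta y|\le\Delta t/2-w$.

**Lemma 6.** *There is a constant $K_1$ such that, with $w=K_1b$, the hubs and numbers can be chosen as follows. The pair $(z(x)-x,h(x))$ is an integrable, translation-covariant function of the weights within distance $w$ of $x$. We have $t(z(x))=t(x)$ and $\|z(x)-x\|\le w/10$. Also $\mathbb EV=0$, and*
$$\mathbb E|V(x,x')|\le CS\,(w+\|x'-x\|)\quad\text{for all pairs},\tag{3}$$
$$\mathbb P\big(X_w(x,x')<-\lambda S\Delta t\big)\le C\lambda^{-3}\quad\text{for }w\text{-admissible pairs and }\lambda>0.\tag{4}$$

*Proof.* **Step 1: preliminary hubs.** Put $A=20b$. Let $\pi_x$ maximize $W$ among paths over the times $|t-t(x)|\le310A$ that stay in the strip $|y-y(x)|\le A$. Break ties covariantly. Let $z_0(x)$ be the site of $\pi_x$ at time $t(x)$.

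We claim that the part of $\pi_x$ with $|t-t(x)|\le10A$ has expected cost at most $CSb$. Take a $b$-sweeper $\zeta$ and an $A$-sweeper $\zeta'$ about the line $y=y(x)$. The path $\zeta$ stays in the strip.

During the first $300A$ time units we can pass from $\pi_x$ to $\zeta$ inside the strip, using only edges of $\zeta'$. This is trivial if $\pi_x$ and $\zeta$ meet. Otherwise one stays left of the other. Since $\zeta'$ crosses the strip in both directions, it then has a subpath from $\pi_x$ to $\zeta$ lying between them. In the same way we can return to $\pi_x$ during the last $300A$ time units.

By optimality, the bypassed part of $\pi_x$ costs at most $c(\zeta)+c(\zeta')$. This proves the claim.

**Step 2: joining hubs.** Let $w_0$ be a large constant multiple of $b$, and let $(x,x')$ be $w_0$-admissible. We join $x-(0,2A)$ to $x'+(0,2A)$ by a zigzag with slopes $\pm1/2$.

The total durations of the two slopes must be $d_\pm=\Delta t/2\pm(\Delta y+4A)$, and both are at least $16A$. Put $k=\lfloor\min(d_+,d_-)/(8A)\rfloor-1$. Alternate $k+1$ equal pieces of positive slope with $k$ equal pieces of negative slope. All pieces last at least $8A$, and those of one kind last at most $24A$. So the zigzag stays within $CA$ of the chord.

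A path following this zigzag crosses the strip of $\pi_x$ during its first $8A$ time units. It crosses the strip of $\pi_{x'}$ during its last $8A$ time units. It therefore meets both paths.

Let $T_0(x,x')$ be the maximal $W$-weight from $z_0(x)$ to $z_0(x')$ within $w_0$ of the chord. If $w_0/b$ is large enough, we have shown that
$$\mathbb E\,|U(z_0(x),z_0(x'))-T_0(x,x')|\le CS\Delta t.\tag{5}$$
Moreover, $T_0(x,x')$ depends only on weights within distance $w_0$ of the chord.

**Step 3: the potential.** Let $B_x$ be the ball of radius $100w_0$ about $x$. For a site $o$ with sufficiently large time, put
$$\phi_x=U(z_0(x),o),\qquad h_0(x)=\mathbb E[\phi_x\mid\omega|_{B_x}].$$
By Lemma 4, $h_0(x)$ does not depend on $o$. Define $V_0$ from $z_0,h_0$ as $V$ was defined from $z,h$.

Let $(x,x')$ be $w_0$-admissible with $\Delta t\le10w_0$, and put $B=B_x\cup B_{x'}$. We claim that
$$\mathbb E\,\big|\mathbb E[\phi_x\mid\omega|_B]-h_0(x)\big|\le CSw_0.\tag{6}$$
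Partition $B\setminus B_x$ into a bounded number of cells of diameter at most $w_0$. Add them to the conditioning one at a time.

A cell $Q$ cannot be within distance $w_0$ of both chords from $x$ to $x+(200w_0,\pm40w_0)$. Let $x''$ be the endpoint of a chord that is farther than $w_0$ from $Q$. By (5), $\phi_x$ is within $CSw_0$ in $L^1$ of
$$T_0(x,x'')+U(z_0(x''),o).$$
The first term is a function of the weights outside $Q$. The second is independent of $\omega|_B$, by Lemma 4. So adding $Q$ does not change the conditional expectation of either term. Summing over the cells proves (6). The same bound holds for $x'$.

By (5), $\phi_x-\phi_{x'}$ is within $CSw_0$ in $L^1$ of a function of $\omega|_B$. With (6), this gives $\mathbb E|V_0(x,x')|\le CSw_0$.

Any two sites $x,x'$ at distance at most $w_0$ both form such a pair with $x+(8w_0,0)$. Additivity therefore gives (3) for $V_0$, with $w_0$ in place of $w$.

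Put $X_0(x,x')=T_0(x,x')-h_0(x)+h_0(x')$. For $w_0$-admissible pairs, $\mathbb E|X_0|\le CS\Delta t$. The variable $X_0$ depends only on weights within distance $w_1:=100w_0$ of the chord.

**Step 4: best of three.** For $i\in\{-1,0,1\}$ put $f_i=(100w_1,10iw_1)$, and let
$$D(x)=\sum_i\big(|X_0(x,x+f_i)|+|X_0(x-f_i,x)|\big).$$
The values of $D$ at the three *candidates* $x+(0,30jw_1)$, $j\in\{-1,0,1\}$, are independent. Let $x^*$ be the first candidate minimizing $D$. Set
$$z(x)=z_0(x^*),\qquad h(x)=h_0(x^*),\qquad w=1000w_1.$$
Summing over the nine pairs of candidates gives (3). The field $V$ differs from $U$ by increments of a stationary integrable field, so $\mathbb EV=0$.

For a $w$-admissible pair, concatenation gives
$$X_w(x,x')_-\le D(x^*)+D(x'^*)+\sum_{p,p'}\min_i|X_0(p+f_i,\,p'-f_{-i})|,$$
where $p,p'$ range over the candidates for $x,x'$. For fixed $p,p'$, the three pairs in the minimum are $w_0$-admissible and use disjoint sets of weights.

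Each of the eleven terms on the right is thus a minimum of three independent nonnegative variables of mean at most $CS\Delta t$. Markov's inequality gives (4). ∎

From now on put $s=Sw$, and let "admissible" mean $w$-admissible. By (2)–(4), the maximizing path for $X_w$ of an admissible pair has expected cost at most $CS\Delta t$.

Call a pair *central* if $\Delta t\ge4w$ and $|\Delta y|\le\Delta t/4$. Central pairs are admissible.

**Lemma 7.** *For a central pair with $\Delta t=nw$, we have $\mathbb E|X_\infty|+\mathbb E|V|\le Csn^\chi$. For all pairs,*
$$\mathbb E|V(x,x')|\le Cs\,(1+\|x'-x\|/w)^\chi.\tag{7}$$

*Proof.* For bounded $n$, use (3) and (4). For large $n$, put $r=n^\chi w$.

Take sites $p,p'$ nearest to the chord at times $t(x)+300r$ and $t(x')-300r$. The maximizing paths for $X_w(x,p)$ and $X_w(p',x')$ stay within $r$ of the chord. So an $r$-sweeper about the chord meets both. Put $Y=X_{20r}(x,x')$. Since $\rho(r)\le S(b/r)^\kappa$,
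$$-\mathbb EY=\mathbb E(V-Y)\le CSr+C\rho(r)nw\le Cs(n^\chi+n^{1-\kappa\chi})\le Csn^\chi.$$

Let $Y'$ be the translate of $Y$ by $d=(0,100r)$. It is an independent copy of $Y$. Both variables are at most
$$V(x,x')+|V(x,x+d)|+|V(x',x'+d)|.$$
By Jensen's inequality and (3),
$$\mathbb E\max(Y,\mathbb EY)\le\mathbb E\max(Y,Y')\le CSr.$$
Hence $\mathbb E|Y|\le Csn^\chi$. Since $Y\le X_\infty\le V$, the first claim follows. For (7), use a later site that forms a central pair with both $x$ and $x'$. ∎

**Lemma 8.** *If $t(d)\ge0$ and $\|d\|\le Dw$, then $\mathbb P(X_\infty(x,x+d)>\lambda s)\le C_D\lambda^{-q}$ for all $\lambda>0$.*

*Proof.* Constants in this proof may depend on $D$. Call the event $E_x$ and its probability $\theta$. We may assume $\lambda$ is large. Then $\theta\le1/8$, by (2) and (3).

Put $n=\lfloor c_1\lambda^{1/\chi}\rfloor$ and $f=(4w,0)$. Take an $n\times n$ grid of sites $x$ with spacing $Cw$, wide enough that the events $E_x$ are independent. Choose $o,o'$ within distance $Cnw$ of the grid so that all pairs $(o,x-f)$ and $(x+d+f,o')$ are central. By Lemma 7, if $c_1$ is small, each of
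$$X_\infty(o,x-f),\qquad X_\infty(x+d+f,o'),\qquad V(o,o')$$
has $L^1$ norm at most $\lambda s/100$. The first two are independent of $E_x$, because they use different time levels.

Let $A_x\subset E_x$ be the event that, in addition, these first two variables and the two variables $X_w(x-f,x)$ and $X_w(x+d,x+d+f)$ are all at least $-\lambda s/8$. By Markov's inequality and (4),
$$\mathbb P(A_x)\ge0.84\,\theta-C\lambda^{-3}.$$
On $A_x$, additivity of $V$ and (2) give $V(o,o')\ge\lambda s/2$. Hence $\mathbb P(\bigcup_xA_x)\le1/50$.

Suppose that $\theta\ge\max(C'\lambda^{-3},n^{-2})$ with $C'$ large. Then $\mathbb P(A_x)\ge\theta/2$, and we can choose $k$ grid sites with $k\theta\in[1/8,1/4]$. Bonferroni's inequality gives
$$\mathbb P\Big(\bigcup_xA_x\Big)\ge\frac{k\theta}2-\frac{(k\theta)^2}2\ge\frac7{128},$$
a contradiction. So $\theta\le C\lambda^{-q}$. ∎

## 5. Proof of Proposition A

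### 5.1 Tubes along the edge of the cone

Put $\tau=100w$. Fix lattice vectors $u\approx(\tau,\tau)$ and $f\approx(50w,0)$, with $t(u)=\tau$. Write $x^\pm=x\pm f$. For an integer $m\ge2$, define
$$Y(x)=X_r\big(x^-,(x+mu)^+\big),\qquad r=K_2w,$$
where $K_2$ is a large constant that does not depend on $m$. Let $\mathcal C(x)$ be the cost of the maximizing path.

**Lemma 9.** *Given $m$, for every sufficiently large $M$ and then every sufficiently large $b$,*
$$\mathbb P(Y(x)<-Ms)\le Cm/M,\qquad\mathbb E[\mathcal C(x);\,Y(x)\ge-Ms]\le Csm^\chi.$$
*The constant $C$ does not depend on $m$, $M$ or $b$.*

*Proof.* Let $\widehat Y$ be $Y$ clipped to $[-Ms,Ms]$. It suffices to show that
$$\mathbb E\widehat Y\ge-Cs.\tag{8}$$
Indeed, (2) and (7) give $\mathbb EY_+\le Csm^\chi$. So (8) gives $\mathbb E\widehat Y_-\le Csm^\chi$, and both claims follow from Markov's inequality, (2) and (7).

**The skeleton.** Let $n$ be a multiple of $m$, and let $\gamma$ be an edge geodesic of duration $(n+1)\tau$. Fix a lattice vector $d$ with $t(d)=0$ and $w/2\le y(d)\le w$.

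Define $x_k=ku+j_kd$ for $0\le k\le n$, starting from $j_0=0$. Keep $j_k=j_{k-1}$ if this puts $x_k$ within $2w$ of $\gamma$ at time $k\tau$. Otherwise choose $j_k$ so that $x_k$ is within $w/2$ of $\gamma$, and call $k$ a *change*.

Always $|j_k-j_{k-1}|\le D$, for a constant $D$. Between successive changes, $y(\gamma_{k\tau}-ku)$ moves by at least $w$. So by (1), the number $N_n$ of changes satisfies
$$\delta(b):=\limsup_n\mathbb EN_n/n\longrightarrow0\quad\text{as }b\to\infty.\tag{9}$$

**Cutting the geodesic.** Consider the four admissible pairs forming the two routes $x^-\to x\pm(0,4w)\to x^+$. Let $H(x)$ be the sum of the negative parts of their $X_w$ values. Realize each route by concatenating the two maximizing paths.

At time $k\tau$, the geodesic $\gamma$ lies between the two routes at $x_k$. These routes end at the same hub. So $\gamma$ meets one of them, say $\beta_k$, at a site $p_k$ with time in $[k\tau,k\tau+50w]$. Put
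$$\Phi_k=W(\gamma\text{ up to }p_k)+W(\beta_k\text{ after }p_k)+h(x_k^+).$$
At fixed $b$, the difference between $\Phi_n-\Phi_0$ and $W(\gamma)$ is bounded in $L^1$. Hence
$$\mathbb E(\Phi_n-\Phi_0)=o(n).\tag{10}$$

For $k<k'$, follow $\beta_k$ to $p_k$, then $\gamma$ to $p_{k'}$, then $\beta_{k'}$ to its end. Since $W(\beta_k)-h(x_k^-)+h(x_k^+)\ge-H(x_k)$, this path shows that
$$\Phi_{k'}-\Phi_k\le X_\infty(x_k^-,x_{k'}^+)+H(x_k).$$
If $k'=k+m$ and there is no change in $(k,k+m]$, the path stays within $Cw$ of its chord, with $C$ independent of $m$. We choose $K_2\ge C$. In that case,
$$\Phi_{k+m}-\Phi_k\le Y(x_k)+H(x_k).\tag{11}$$
In all cases $\Phi_{k+1}-\Phi_k\le\Pi(x_k)$, where
$$\Pi(x)=H(x)+\max_{|j|\le D}X_\infty\big(x^-,(x+u+jd)^+\big)_+.$$
By (4) and Lemma 8, $\mathbb P(\Pi(x)>\lambda s)\le C\lambda^{-q}$. The variable $\Pi(x)$ depends only on weights within distance $Cw$ of $x$.

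**Summing over blocks.** Put
$$Z(x)=\widehat Y(x)+\min(H(x),Ms),\qquad R_k=\sum_{i=k}^{k+m-1}\big(\Pi(x_i)-Ms/m\big)_+.$$
We claim that
$$\Phi_{k+m}-\Phi_k\le Z(x_k)+R_k+2Ms\,\mathbf 1\{\text{a change in }(k,k+m]\}.\tag{12}$$
The left side is always at most $Ms+R_k$. This proves (12) if there is a change or if $Y(x_k)\ge Ms$. Otherwise use (11), together with $Y(x_k)\le\widehat Y(x_k)$ and $(H(x_k)-Ms)_+\le R_k$.

We sum (12) over $k=0,m,\dots,n-m$. Since $q>2$, Lemma 1 gives
$$\mathbb E\sum_kR_k\le Cns\,(M/m)^{1-q/2}.$$

For a deterministic skeleton, the variables $Z(x_k)$ are identically distributed and bounded by $2Ms$. Those in alternate blocks are independent. By Hoeffding's inequality, their sum exceeds $(n/m)(\mathbb EZ+s)$ with probability at most $2e^{-c_2n/(mM^2)}$.

There are at most $\sum_{i\le\epsilon n}\binom ni(2D)^i$ skeletons with at most $\epsilon n$ changes. Choose $\epsilon=\epsilon(m,M)>0$ so small that the union bound over these skeletons tends to zero. By (9), $\limsup_n\mathbb P(N_n>\epsilon n)\le\delta(b)/\epsilon$.

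Now take expectations, divide by $n/m$ and let $n\to\infty$. Using (10) and $\mathbb EH\le Cs$, we obtain
$$0\le\mathbb E\widehat Y+Cs+Cms\,(M/m)^{1-q/2}+Ms\,\delta(b)\,(3/\epsilon+2m).$$
Taking $M$ large and then $b$ large proves (8). ∎

### 5.2 Short pieces of tubes

Put $b'=r+100w$, which is a constant multiple of $b$. Fix a constant integer $k_0$ with $k_0\tau\ge100b'$, and take $m$ to be a multiple of $k_0$.

Let $c^+(x)$ be the least cost of a path over the times $[t(x),t(x)+k_0\tau]$ within $r+60w$ of the line $x+\mathbb Ru$. Cutting the maximizing path for $Y(x)$ into pieces gives
$$\sum_{0\le i<m/k_0}c^+(x+ik_0u)\le\mathcal C(x).$$
Let $\mathcal G^+(x)$ be the event that $Y(x-ik_0u)\ge-Ms$ for all $0\le i<m/k_0$. Stationarity and Lemma 9 give
$$\mathbb E[c^+(x);\mathcal G^+(x)]\le\frac{k_0}m\,\mathbb E[\mathcal C(x);Y(x)\ge-Ms]\le Csm^{\chi-1},\tag{13}$$
and $\mathbb P(\mathcal G^+(x)^c)\le Cm^2/M$. The event $\mathcal G^+(x)$ depends only on weights at times within $2m\tau$ of $t(x)$.

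The same argument at the edge $y=-t$ gives $c^-$ and $\mathcal G^-$ with the same bounds.

### 5.3 Assembling a cheaper path

Let $\Lambda$ be the line $y=t/2$. The other slope is treated in the same way.

Build a bi-infinite $b'$-sweeper $\zeta$ about $\Lambda$ with $\sigma=1$. For each extended piece, use the path attaining $c^\pm(x)$, where $x$ is a site nearest to the start of that piece. For large $b$ this path is within $b'$ of the piece, as required.

Put $L=m\tau$, with $m$ large enough that $L\ge600b'$. Call the block $[jL,(j+1)L]$ *good* if $\mathcal G^\pm(x)$ holds for every extended piece that meets it in time. Otherwise call it *bad*. Each block involves at most $Cm$ pieces. So by (13),
$$\mathbb E[\text{cost of }\zeta\text{ in a block};\ \text{the block is good}]\le Csm^\chi.\tag{14}$$
A block is bad with probability at most $\theta:=Cm^3/M$, which we may assume is at most $1/2$. The states of blocks whose indices differ by at least 7 depend on disjoint sets of weights. So $k$ given consecutive blocks are all bad with probability at most $\theta^{k/7}$.

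We now repair $\zeta$ on the bad blocks in $[0,NL]$. Let $p_j$ be the site at time $jL-300b'$ lying $2w$ to the right of $\Lambda$. Let $p_j'$ be the site at time $jL+300b'$ lying $2w$ to its left.

If $[jL,j'L]$ is a maximal run of bad blocks in $[0,NL]$, then $(p_j,p'_{j'})$ is admissible. The maximizing path for $X_w(p_j,p'_{j'})$ stays within $b'$ of $\Lambda$. So $\zeta$ meets it during the $300b'$ time units before the run, and again during those after the run. Replace $\zeta$ by this path between the two meetings. Repairs of different runs do not overlap.

By (2), the repair costs at most
$$\sum_{i=j}^{j'-1}|V(p_i,p_{i+1})|+|V(p_{j'},p'_{j'})|+X_w(p_j,p'_{j'})_-.$$
By (7), the $V$-terms of all runs together have expectation at most $CNsm^\chi$.

For a fixed stretch of $k$ blocks, (4) bounds the $L^2$ norm of the last term by $Ckms$. By the Cauchy–Schwarz inequality, these terms have total expectation at most
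$$N\sum_{k\ge1}Ckms\,\theta^{k/14}\le CNms\,\theta^{1/14}.$$

The repaired path stays within $20b'$ of $\Lambda$. Adding (14), dividing by $NL=100Nmw$ and applying Lemma 5, we get
$$\rho(21b')\le CS\big(m^{\chi-1}+\theta^{1/14}\big).$$
The ratio $K=21b'/b$ is independent of $m$ and $M$. Choose $m$ large, then $M$, then $b$. This proves Proposition A. ∎

## 6. Proof of Theorem 2

Take $\varepsilon=K^{-2}$ in Proposition A. For large $b$,
$$S(Kb)=\sup_{\lambda\ge1}\lambda^\kappa\rho(K\lambda b)\le K^{-2}\sup_{\lambda\ge1}\lambda^\kappa S(\lambda b)\le K^{-2}S(b).$$
Iterating, and using that $\rho$ is nonincreasing, gives $\rho(b)\le Cb^{-2}$.

**The function $a$ is bounded.** We claim that there is $C_0$ such that
$$a(x)\le C_0\quad\text{whenever }t(x)\text{ is large and }|y(x)|\le t(x)/4.\tag{15}$$
Put $b_k=20^kb_0$, and let $k^*$ be the largest $k$ with $2000b_k\le t(x)$. For $k<k^*$, let $\zeta_k$ be a $b_k$-sweeper about $[0,x]$ over the times $[0,600b_{k+1}]$. Let $\zeta_{k^*}$ be a $b_{k^*}$-sweeper over $[0,t(x)]$.

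Since $\zeta_k$ stays within $b_{k+1}$ of the chord, it meets $\zeta_{k+1}$ during $[300b_{k+1},600b_{k+1}]$. A deterministic path from $0$ along the chord meets $\zeta_0$ by time $300b_0$. We can therefore pass from $0$ to $\zeta_{k^*}$ before time $t(x)/2$.

The same construction, read backwards from $x$, leads from $\zeta_{k^*}$ to $x$ after time $t(x)/2$. The resulting path has expected cost at most $C+C\sum_kb_k\rho(b_k)<\infty$. Its cost is at least $U(0,x)-T(0,x)$, which has mean $a(x)$. This proves (15).

**Conclusion.** Suppose that $\ell(e_i)<\omega^*$ for some $i$. For $k$ large and $d=ke_i$, we then have $\mathbb P(T(0,d)\ge2C_0+2)>0$.

Among the sites $x$ with $t(x)=n$ and $|y(x)|\le n/8$, let $\hat x$ maximize $T(x,x+d)$. These variables are i.i.d. and integrable. So $\mathbb ET(\hat x,\hat x+d)\ge2C_0+1$ for large $n$.

The choice of $\hat x$ uses only weights at times in $(n,n+k]$. Let $o$ be a site with $t(o)=2n+k$ and $|y(o)|\le2v$. By independence and (15),
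$$\mathbb ET(0,o)\ge\mathbb ET(0,\hat x)+\mathbb ET(\hat x,\hat x+d)+\mathbb ET(\hat x+d,o)\ge1.$$
This contradicts $a(o)\ge0$.

Hence $\ell(e_1),\ell(e_2)\ge\omega^*$, and in particular $\omega^*<\infty$. On the flat cone,
$$\omega^*|x|_1\ge g(x)=\ell(x)\ge\omega^*|x|_1.$$
The last assertion of Theorem 2 follows from (F2). ∎

## 7. Proof of Theorem 1

We return to ordinary coordinates, and $t$ is again the displacement parameter. The reflection, planting and averaging ideas below come from [2]. We give proofs because our assumptions are weaker.

**The rate function.** By (F2), $\mu_0<\omega^*$. For $r<\omega^*$, the sequence $-\log\mathbb P(G(0,x_n(t))\ge rn)$ is subadditive and eventually finite. So $\mathcal J_t(r)$ exists and is finite. Concatenation shows that it is jointly convex in $(t,r)$. In particular, it is continuous in $r<\omega^*$.

We need two standard estimates (compare [3, 8]). For every $\varepsilon>0$ there are $C,c>0$ such that
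$$\mathbb P\big(G(0,x)\ge g(x)+\varepsilon|x|_1\big)\le Ce^{-c|x|_1},\tag{16}$$
$$\mathbb P\big(G(0,(n,n))\le2n(\mu_0-\varepsilon)\big)\le Ce^{-cn^2}.\tag{17}$$

For (16), put $n=|x|_1$ and write $\omega=\min(\omega,B)+(\omega-B)_+$. The Azuma–Hoeffding inequality handles the first part. For the second, record the position of the path every $L$ steps. Choose $B$ so large that $(\mathbb Ee^{\alpha(\omega_0-B)_+})^{(L+1)^2}\le2$. Some path then collects excess at least $\varepsilon n/2$ with probability at most $(2L+2)^{\lceil n/L\rceil}e^{-\alpha\varepsilon n/2}$. This decays exponentially if $L$ is large.

For (17), fix $L$ with $\mathbb EG(0,(L,L))\ge2L(\mu_0-\varepsilon/2)$. For $0\le i\le\delta n$, take the diagonal chain of $L\times L$ squares in $[0,n]^2$ starting at $(3iL,0)$. These chains are disjoint, and $G(0,(n,n))$ dominates the sum of passage times along each. For small $\delta$, each sum is at most $2n(\mu_0-\varepsilon)$ with probability at most $e^{-cn}$. Independence gives (17).

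By Theorem 2 and symmetry, $\mu_t<\mu_0$ for $t\ne0$. So (16) gives $\mathcal J_t(\mu_0)>0$. Also $\mathcal J_0(\mu_0)=0$, by (F1) and continuity in $r$. Convexity now shows that the rate is strictly increasing on $[0,1/2]$.

**Upper bound.** Put $k_n=\lfloor n/2+tn\rfloor$ and $j=2k_n-n$. On each of the three events, $\Gamma_n$ visits one of at most $n+1$ sites $x$ with $x_1-x_2=j$.

Reflect the displacement from $x$ to $(n,n)$ in the diagonal. This shows that $G(0,x)+G(x,(n,n))$ is stochastically dominated by $G(0,(n+j,n-j))$. Moreover $(n+j,n-j)\le x_{2n+C}(t)$ for a constant $C=C(t)$.

By (17), each event therefore has probability at most
$$Ce^{-cn^2}+(n+1)\,e^{-2n\mathcal J_t(\mu_0-2\varepsilon)+o(n)}.$$
Let $\varepsilon\downarrow0$.

**Lower bound for $t<1/2$.** Fix $t'\in(t,1/2)$, numbers $\mu_0<r'<r<\omega^*$, and a large $L$. Put $x=x_L(t')$ and $k=\lfloor n/|x|_1\rfloor$.

Let $\Theta$ concatenate $k$ rightmost geodesics with displacement $x$, then $k$ with the reflected displacement, and then a fixed path of bounded length to $(n,n)$. Let $A$ be the event that all $2k$ geodesics have weight at least $rL$. By independence,
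$$\lim_{L\to\infty}\lim_{n\to\infty}n^{-1}\log\mathbb P(A)=-2\mathcal J_{t'}(r).$$
On $A$, any $i$ consecutive sites of $\Theta$ have total weight at least $ri-C_L$.

Let $B$ be the event that every path in $[0,n]^2$ that avoids $\Theta$ and has $i\ge n^{1/3}$ sites has total weight less than $r'i$.

Condition on $\Theta=\pi$ and on the weights on $\pi$. These data determine $A$. The event $\{\Theta=\pi\}$ is decreasing in the other weights. By Harris' inequality, those weights are conditionally dominated by i.i.d. ones. Since $g\le\mu_0|\cdot|_1$, (16) and a union bound give $\mathbb P(B\mid A)\ge1/2$ for large $n$.

On $A\cap B$, an excursion from $\Theta$ with at least $n^{1/3}$ interior sites is lighter than the part of $\Theta$ that it bypasses. So $\Gamma_n$ stays within $O(n^{1/3})$ of $\Theta$. For large $L$ and $n$, the second and third events of Theorem 1 then occur.

Let $L\to\infty$, and then let $(t',r)\to(t,\mu_0)$ along a segment. Convexity gives the required lower bound for these two events.

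For the first event, let $m_i$ be the first coordinate of the midpoint of the rightmost geodesic from $(i,-i)$ to $(n+i,n-i)$. By planarity, $m_i$ is nondecreasing. So the stationary sequence $m_i-i$ decreases by at most one per step. Its terms with indices $0$ and $n+1$ are independent. Therefore
$$(n+2)\,\mathbb P(m_0=k_n)\ge\mathbb P(m_0\ge k_n)\,\mathbb P(m_0<k_n).$$
The last factor tends to 1, by the upper bound and the positivity of the rate.

**Lower bound for $t=1/2$.** Let $\Theta$ be the corner path through $(n,0)$. Let $A$ be the event that each of its $\lfloor2n/L\rfloor$ successive groups of $L$ sites has weight at least $rL$. Define $B$ as before.

Let $E$ be the following event: within distance $2n^{1/3}$ of the corner, the weights on $\Theta$ are at least a fixed median of $\omega_0$, and all other weights are at most that median.

The events $A$, $B$ and $E$ are increasing in the weights on $\Theta$ and decreasing in the others. Harris' inequality gives
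$$\mathbb P(A\cap B\cap E)\ge\tfrac12\,\mathbb P(A)\,e^{-Cn^{2/3}}.$$
Every excursion from $\Theta$ bypasses the corner. On $A\cap B\cap E$, neither a long nor a short excursion is heavier than the part it bypasses. So $\Gamma_n=\Theta$, and all three events occur. Let $L\to\infty$ and then $r\downarrow\mu_0$. ∎

## References

1. P. Agarwal, *Large deviation principle for last passage percolation models*, arXiv:2504.17172.
2. T. Alberts, R. Basu, S. Groathouse and X. Shen, *Large deviations of geodesic midpoint fluctuations in last-passage percolation with general i.i.d. weights*, arXiv:2502.00942.
3. R. Basu, S. Ganguly and A. Sly, *Delocalization of polymers in lower tail large deviation*, Comm. Math. Phys. 370 (2019), 781–806.
4. M. Damron and J. Hanson, *Busemann functions and infinite geodesics in two-dimensional first-passage percolation*, Comm. Math. Phys. 325 (2014), 917–963.
5. R. Durrett and T. M. Liggett, *The shape of the limit set in Richardson's growth model*, Ann. Probab. 9 (1981), 186–193.
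6. C. Janjigian, F. Rassoul-Agha and T. Seppäläinen, *Differentiability of the shape function in the planar corner growth model*, arXiv:2611.33433.
7. C. Janjigian, F. Rassoul-Agha and T. Seppäläinen, *Geodesics with a common direction in the planar corner growth model*, arXiv:2612.13572.
8. H. Kesten, *Aspects of first passage percolation*, Lecture Notes in Math. 1180, Springer, 1986, 125–264.
9. J. B. Martin, *Limiting shape for directed percolation models*, Ann. Probab. 32 (2004), 2908–2937.
10. OpenAI, *Strict convexity and differentiability of the planar exponential first-passage limit shape*, preprint, 24 September 2026, github.com/openai/math.
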